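# Automatic Smoothing for Non-Smooth Convex Circuits: $O(1/\epsilon)$ Complexity in Every $\ell_p$ Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the formula defining a non-smooth convex function is enough to obtain the $O(1/\epsilon)$ rate of Nesterov's smoothing, with the constants of the black-box theory. Let $f$ be computed from affine functions by a circuit of depth $h$ made of non-negative sums and monotone convex gates. Suppose that $f$ is $G$-Lipschitz in the $\ell_p$ norm on $\mathbb R^d$, where $1\le p\le\infty$, and that a minimizer lies within distance $R$ of the starting point. We give a deterministic method that finds an $\epsilon$-optimal point in $O(1+h^3\log(2d)\,GR/\epsilon)$ passes through the circuit. Here $G$ is the true Lipschitz constant, whatever cancellations occur in the circuit, and the method does not need to know it. Subgradient-oracle methods need $(GR/\epsilon)^{\max\{2,p\}}$ steps in high dimension, and $\Omega(d)$ steps when $p=\infty$. For every formula built from sums and maxima, $h$ can be made logarithmic in its size. Under a local error bound with exponent $\theta$, the dependence on the accuracy drops to $\widetilde O(1/\epsilon^{1-\theta})$. The same technique gives a Frank–Wolfe method with rate $\widetilde O(1/T^2)$ on every polytope described by a dynamic program of small depth.

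## 1 Introduction

We study the problem
$$\min_{x\in\mathbb R^d}F(x)\triangleq f(x)+g(x),\tag{1}$$
where $f$ is convex and $G$-Lipschitz in the $\ell_p$ norm, and $g$ is a simple closed convex function that includes any constraints. Let $R$ bound the $\ell_p$ distance from the starting point to a solution.

With only a subgradient oracle for $f$, one needs $\Omega((GR/\epsilon)^{\max\{2,p\}})$ queries in high dimension, and $\Omega(d)$ queries for $p=\infty$ (Nemirovski and Yudin, 1983). Nesterov (2005) obtained $O(1/\epsilon)$ for $f(x)=\max_{u\in\Omega}\langle Ax,u\rangle-\phi(u)$. The homotopy smoothing (HOPS) algorithm of Xu et al. (2016) improves this to $\widetilde O(1/\epsilon^{1-\theta})$ under a local error bound.

These results require the user to write $f$ as a single maximum over a tractable set and to design prox functions for both variables. The constant then depends on that design and can be far larger than $GR$. For $p>2$, the primal prox function alone costs a power of $d$. In practice, however, convex functions are written by nesting sums, maxima and norms (Grant et al., 2006). It is natural to ask whether such a description is by itself sufficient for the fast rate, with the black-box constant $GR$.

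We prove that it is, up to factors of the nesting depth and $\log d$. Our algorithm, automatic smoothing (AUTOS), has the following guarantees.

- For every $p\in[1,\infty]$ and every convex circuit of depth $h$, it needs $O(1+\kappa_ph^3GR/\epsilon)$ passes, where $\kappa_p\le2+\ln d$ (Theorem 4).
- Under a local error bound with constants $(c,\theta)$, it needs $\widetilde O(h^3cG/\epsilon^{1-\theta})$ passes (Theorem 5).
- For $p=2$, a variant depends linearly on the depth and admits wide gates such as the largest eigenvalue (Theorem 6).
- Used in place of linear optimization in the Frank–Wolfe method, it gives the rate $\widetilde O(1/T^2)$ (Theorem 7).

AUTOS has no global smoothing parameter. Each node derives its own from the past movement of the iterates. The analysis rests on two complementary inequalities. The total smoothing loss is bounded by a Rademacher average of the primal steps (Theorem 2). A history-dependent primal regularizer gains back that same quantity in every $\ell_p$ norm (Lemma 3).

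## 2 Related Work

Besides Nesterov's smoothing, the rate $O(1/\epsilon)$ for one max-structure is attained by mirror prox (Nemirovski, 2004) and the primal-dual method of Chambolle and Pock (2011). It is optimal for $\|Ax-b\|_2$ among deterministic methods that access $A$ through products (Nemirovski, 1992). Our method is of this kind, so its exponent is optimal for our class.

Two special geometries are better understood. Sherman (2017) obtained $\widetilde O(1/\epsilon)$ for a maximum of affine functions over the cube, using area convexity; see also Jambulapati and Tian (2023). Theorem 4 gives this rate for all shallow circuits and all $p$. For a maximum of affine functions over the $\ell_1$ or $\ell_2$ ball, Karmarkar et al. (2026) need only $\widetilde O(\epsilon^{-2/3})$ products. We do not improve on that case.

Nested functions have been smoothed node by node (Beck and Teboulle, 2012; Mensch and Blondel, 2018; Jordan et al., 2023), treated with dilated prox functions (Hoda et al., 2010), and dualized layer by layer (Zhang and Lan, 2020). The constants there are assembled from bounds on the individual nodes or layers. To our knowledge, no earlier $O(1/\epsilon)$ bound for nested functions is in terms of $G$, which is itself hard to compute (see Das et al., 2026). Under the local error bound with $p=2$, the restarted subgradient method of Yang and Lin (2018) takes $\widetilde O((cG/\epsilon^{1-\theta})^2)$ steps. Theorem 5 gives the square root of this, up to the depth factor.

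We borrow several ideas from online learning. Placing a learner at each node follows regret circuits (Farina et al., 2019). We use optimistic updates (Rakhlin and Sridharan, 2013) and second-order corrections (Steinhardt and Liang, 2014). Foster et al. (2017) introduced the use of Burkholder functions to bound regret by empirical Rademacher complexity. Our primal regularizer is related to the movement-based steps of Ene et al. (2021) for $p\ge2$, and to the pathwise Doob inequality (Acciaio et al., 2013) for $p<2$. The sampling argument in Section 5 is in the spirit of Nikishin (1970).

## 3 Preliminaries

**Definition 1 (Convex circuit).** A convex circuit is a directed acyclic graph in which each node $v$ computes a function $f_v$, and the root computes $f$. A *leaf* computes $\langle a_v,x\rangle+b_v$. Any other node computes
$$f_v(x)=\max_{u\in U_v}\ \sum_iu_if_i(x)-\phi_v(u),\tag{2}$$
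where $i$ runs over the inputs of $v$, the set $U_v$ is compact, convex and consists of non-negative vectors, and $\phi_v$ is convex and continuous. If $U_v$ is a single point, $v$ is a *sum node* and may have any number of inputs. Otherwise $v$ is a *gate* and has at most two inputs. The *depth* $h_v$ is the largest number of gates on a path from a leaf to $v$. We write $h\ge1$ for the depth of the root and $S$ for the number of nodes and edges.

Examples of gates are $\max\{y_1,y_2\}$, $\log(e^{y_1}+e^{y_2})$ and $\|(y_1^+,y_2^+)\|_q$. Maxima and norms of $m$ terms are trees of depth $O(\log m)$. A Lipschitz convex function of two affine arguments becomes monotone when a linear function is added, and a sum node can subtract it again.

**Assumption 1.** (i) $f$ is computed by a convex circuit and is $G$-Lipschitz on $\mathbb R^d$ in the $\ell_p$ norm. (ii) $g$ is proper, closed and convex, and we can minimize $g$ plus a separable convex function. For $p=2$, the proximal mapping of $g$ suffices.

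Let $A$ be the matrix with rows $a_v$. A *pass* consists of $O(1)$ products with $A$ and $A^\top$, $O(S+d)$ scalar operations, $O(1)$ convex problems in at most two variables per gate, and one step as in (ii). As is usual for proximal methods, these subproblems are assumed to be solved exactly.

A *policy* selects $u_v\in U_v$ at every non-leaf node. It defines affine minorants $\ell_v\le f_v$ by $\ell_v=f_v$ at leaves and $\ell_v=\sum_iu_{v,i}\ell_i-\phi_v(u_v)$ elsewhere. Their slopes lie in the sets
$$K_v=\{a_v\}\ \text{ at leaves},\qquad K_v=\bigcup_{u\in U_v}\sum_iu_iK_i\ \text{ elsewhere}.$$
Define the seminorm $N_v(\xi)=\max_{a,a'\in K_v}\langle a-a',\xi\rangle$, and write $N$ for the one at the root. Then
$$\sum_iu_iN_i(\xi)\le N_v(\xi)\quad(u\in U_v),\qquad\qquad N(\xi)\le2G\|\xi\|_p.\tag{3}$$
The first inequality holds because $\sum_iu_iK_i\subseteq K_v$. For the second, induction shows that $f_v$ differs from the support function of $K_v$ by a bounded function. At the root, that support function is therefore at most $G\|\xi\|_p$.

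## 4 Automatic Smoothing

### 4.1 Fixed smoothing parameters and cancellations

Fixed parameters cannot give our result. Consider $\|(|x|+y)_+\|_2$ on $\mathbb R^{2d}$, which is $\sqrt2$-Lipschitz. Smooth the outer norm, and replace each $|x_j|$ by a Huber function with parameter $\mu_j$. Letting $y$ tend to infinity along the $j$-th axis shows that the smoothness constant is at least $1/\mu_j$. Letting it tend to infinity along $(1,\dots,1)$ shows that the error is at least $\sum_j\mu_j/(2\sqrt d)$. The product of error and smoothness is thus at least $\sqrt d/2$, and Nesterov's bound acquires a factor $d^{1/4}$.

A second difficulty is that the slopes $a_v$ can be much larger than $G$. We remove such cancellations first. For a vector $z$ indexed by the leaves, put $H_v(z)=z_v$ at leaves and $H_v(z)=\max_{u\in U_v}\sum_iu_iH_i(z)$ elsewhere. Each $H_v$ is convex, non-decreasing and positively homogeneous.

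**Lemma 1 (Centering).** *There is an affine function $\ell^0$ and a circuit for $f-\ell^0$ of depth $h$ and size $O(S)$, whose gates have at most six inputs, with the following properties. Its policies correspond to those of the original circuit, with root minorants differing by $\ell^0$, and a pass has the same order of cost. Its leaf slopes $a_v$ and root function $H$ satisfy*
$$H\big((|\langle a_v,\xi\rangle|)_v\big)\le2hN(\xi)\quad\text{for all }\xi,$$
*where $N$ is the seminorm of the original circuit.*

The proof is in Appendix A.

### 4.2 The smoothing pass

Fix weights $w_t>0$ and let $W_t=\sum_{s\le t}w_s$. In round $t$ we output a minorant $\ell_t$ of $f$, and only then see the next point $x_t$. Put
$$\Delta_t=w_t(x_t-x_{t-1}),\qquad\bar x=\frac1{W_T}\sum_{t\le T}w_tx_t,\qquad\mathrm{Reg}_T=W_Tf(\bar x)-\sum_{t\le T}w_t\ell_t(x_t).$$

Let $\mathrm{KL}(s,s')=s\ln(s/s')-s+s'$. At a gate $v$, let $\hat u_i=\max_{u\in U_v}u_i$, and discard inputs with $\hat u_i=0$. Then $0\le\mathrm{KL}(u_i,\hat u_i)\le\hat u_i$ on $U_v$.

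For an integer $k\ge0$, let $C_k=\{(\delta,\mu):\mu>0,\ k\delta<\mu\}\cup\{(0,0)\}$. On this convex cone define $\psi_k(0,0)=0$ and
$$\psi_k(\delta,\mu)=\frac{\mu\delta}{\mu-k\delta}=\delta+\frac{k\delta^2}{\mu-k\delta}.$$
This function is sublinear, non-increasing in $\mu$, and non-decreasing in $k$. If $(\delta,\mu)\in C_{k+1}$, direct substitution gives
$$(\psi_1(\delta,\mu),\mu)\in C_k,\qquad\psi_k(\psi_1(\delta,\mu),\mu)=\psi_{k+1}(\delta,\mu).\tag{4}$$

**Algorithm 1 (round $t$, on the centered circuit).** Each node keeps a score $Y_v$ and a smoothing parameter $\mu_v$, both initially zero.

1. From the leaves upward, let each gate choose a maximizer $u_{v,t}\in U_v$ of
$$J_t(u)=\sum_iu_i\big(Y_{i,t-1}+w_t\ell_{i,t}(x_{t-1})\big)-W_t\phi_v(u)-\sum_i\mu_{i,t-1}\mathrm{KL}(u_i,\hat u_i).$$
Here $\ell_{i,t}$ is the minorant given by the choices already made. Output $\ell_t=\ell^0+\ell_{\mathrm{root},t}$, whose slope is found by back-propagation.
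2. Receive $x_t$ and let $e_{v,t}=\langle\nabla\ell_{v,t},\Delta_t\rangle$. At leaves, let $\sigma_{v,t}=(\sum_{s\le t}e_{v,s}^2)^{1/2}$. At all nodes, let $\mu_{v,t}=2hH_v(\sigma_t)$.
3. From the leaves upward, compute
$$\delta_{v,t}=\begin{cases}\mu_{v,t}e_{v,t}/(\mu_{v,t}+he_{v,t})&\text{at a leaf (with }0/0=0),\\ \sum_iu_{v,i}\,\delta_{i,t}&\text{at a sum node},\\ \sum_iu_{v,t,i}\,\psi_1(\delta_{i,t},\mu_{i,t})&\text{at a gate}.\end{cases}$$
4. Set $Y_{v,t}=Y_{v,t-1}+w_t\ell_{v,t}(x_{t-1})+\delta_{v,t}$.

Each leaf under-reports its prediction error $e$, by enough to pay for the curvature of all gates above it.

**Theorem 2.** *Let $\Xi=\sum_{t\le T}\eta_t\Delta_t$, where the $\eta_t$ are independent uniform signs. For every sequence $x_0,\dots,x_T$, Algorithm 1 satisfies*
$$\mathrm{Reg}_T\le74\,h^3\,\mathbb E\,N(\Xi).$$

*Proof.* Adding $\ell^0$ does not change $\mathrm{Reg}_T$, so $f_v$ and $\ell_{v,t}$ below refer to the centered circuit. Each $\mu_{v,t}$ is non-decreasing in $t$, and $\sum_iu_i\mu_{i,t}\le\mu_{v,t}$ for all $u\in U_v$.

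*Step 1: the root does not over-report.* Omitting $t$, we claim that
$$(\delta_v,\mu_v)\in C_{h-h_v},\qquad\psi_{h-h_v}(\delta_v,\mu_v)\le e_v.\tag{5}$$
This also shows that step 3 is well defined.

At a leaf with $\mu_v>0$, we have $\mu_v+he_v\ge h\sigma_v>0$, and substitution gives (5) with equality. If $\mu_v=0$, all terms vanish.

At a gate, put $k=h-h_v$. Every input has $h-h_i\ge k+1$, so $\psi_{k+1}(\delta_i,\mu_i)\le e_i$. By (4), the point $(\delta_v,\sum_iu_i\mu_i)$ is a non-negative combination of points of $C_k$. Monotonicity in $\mu$ and sublinearity give
$$\psi_k(\delta_v,\mu_v)\le\sum_iu_i\psi_{k+1}(\delta_i,\mu_i)\le\sum_iu_ie_i=e_v.$$
Sum nodes are handled in the same way, without (4).

At the root, (5) says that $\delta\le e$. Hence
$$Y_{\mathrm{root},T}\le\sum_tw_t\ell_{\mathrm{root},t}(x_t).\tag{6}$$

*Step 2: each gate loses little.* Fix a gate $v$, write $u_t=u_{v,t}$, and define
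$$\Psi_t=\max_{u\in U_v}\ \sum_iu_iY_{i,t}-W_t\phi_v(u)-\sum_i\mu_{i,t}\mathrm{KL}(u_i,\hat u_i).$$
Then $\Psi_0=0$ and $J_t(u_t)\le\Psi_{t-1}+w_t\ell_{v,t}(x_{t-1})$.

If $\mu_{i,t-1}>0$, then $u_{t,i}>0$, because the entropy has infinite slope at zero. Optimality of $u_t$ gives
$$J_t(u)\le J_t(u_t)-\sum_i\mu_{i,t-1}\mathrm{KL}(u_i,u_{t,i}),$$
where terms with $\mu_{i,t-1}=0$ are omitted. Since the parameters increase,
$$\Psi_t\le J_t(u_t)+\sum_i\ \sup_{0\le s\le\hat u_i}\big\{s\delta_{i,t}-\mu_{i,t-1}\mathrm{KL}(s,u_{t,i})\big\}.$$

Consider one term, and write $\delta=\delta_{i,t}$, $\mu=\mu_{i,t}$ and $X=u_{t,i}\psi_1(\delta,\mu)$. If $\mu=0$, the term and $X$ both vanish. Otherwise let $\lambda=\mu_{i,t-1}/\mu\in[0,1]$. We have $\delta<\mu$ by (5). The conjugate of the entropy and the inequality $\exp(z)\le1/(1-z)$ give
$$\sup_{s\ge0}\{s\delta-\mu\,\mathrm{KL}(s,u_{t,i})\}=\mu u_{t,i}(\exp(\delta/\mu)-1)\le X.$$
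The term is therefore at most $\lambda X+(1-\lambda)\hat u_i\delta^+$. If $\delta\ge0$, use $X\ge0$ and $\delta<\mu$. If $\delta<0$, use $X\ge-\hat u_i\mu$. In both cases the term is at most $X+\hat u_i(\mu_{i,t}-\mu_{i,t-1})$.

Summing over $i$ and $t$ gives $\Psi_T\le Y_{v,T}+\sum_i\hat u_i\mu_{i,T}$. The gate has at most six inputs, and $\hat u_i\mu_{i,T}\le\mu_{v,T}$ for each. By the definition of $\Psi_T$,
$$Y_{v,T}\ge\max_{u\in U_v}\Big\{\sum_iu_iY_{i,T}-W_T\phi_v(u)\Big\}-12\mu_{v,T}.\tag{7}$$
At a sum node, (7) holds with equality and without the last term.

*Step 3: accumulation.* At a leaf, $e_{v,t}-\delta_{v,t}\le e_{v,t}^2/\sigma_{v,t}$. These terms sum to at most $2\sigma_{v,T}\le\mu_{v,T}$. As $f_v$ is affine, $Y_{v,T}\ge W_Tf_v(\bar x)-\mu_{v,T}$. Induction using (2) and (7) gives, at every node,
$$Y_{v,T}\ge W_Tf_v(\bar x)-(1+12h_v)\mu_{v,T}.$$
Together with (6), this yields $\mathrm{Reg}_T\le26h^2H(\sigma_T)$.

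Khintchine's inequality (Szarek, 1976) gives $\sigma_{v,T}\le\sqrt2\,\mathbb E|\langle a_v,\Xi\rangle|$. By monotonicity of $H$, Jensen's inequality and Lemma 1, we get $H(\sigma_T)\le2\sqrt2\,h\,\mathbb EN(\Xi)$. Finally, $52\sqrt2<74$. ∎

**Remark:** Theorem 2 involves no norm on $x$. The geometry enters only through the primal step.

### 4.3 The primal step and the main theorem

Let $1<p<\infty$, $p^*=\max\{p,p/(p-1)\}$ and $w_t=1$. Translate and rescale so that $x_0=0$ and $R=1$; the Lipschitz constant becomes $GR$. Given $\gamma>0$, the primal step is
$$x_t=\arg\min_x\ \sum_{s\le t}\big(\ell_s(x)+g(x)\big)+\gamma\rho_t(x).\tag{8}$$
Put $V_{t,j}=\sum_{s\le t}\Delta_{s,j}^2$ and $Z=(\sum_jV_{T,j}^{p/2})^{1/p}$. The regularizer $\rho_t$ and a normalized movement $z$ are defined as follows.

- For $p\ge2$, let $r_{t,j}=(V_{t,j}/(16p))^{1/2}$ and $z=Z/(4\sqrt p)$. With the convention $0^0=1$, set
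$$\rho_t(x)=\sum_j\Big(|x_j|^p+\tfrac12r_{t-1,j}^{p-2}x_j^2\Big).$$
- For $p<2$, let $m_{t,j}=\max_{s\le t}|x_{s,j}|$ and $z=(\frac{p-1}2)^{1/p}Z$. Set
$$\rho_t(x)=\sum_j\big(|x_j|^p+\chi(x_j,m_{t-1,j})\big),\qquad\chi(y,m)=\begin{cases}pm^{p-1}|y|-(p-1)m^p,&|y|\le m,\\|y|^p,&|y|\ge m.\end{cases}$$

**Lemma 3.** *For any affine functions $\ell_t$ and any $x_*\in\operatorname{dom}g$ with $\|x_*\|_p\le1$,*
$$\sum_{t\le T}\big[(\ell_t+g)(x_t)-(\ell_t+g)(x_*)\big]\le\gamma(3-z^p).$$
*Moreover, $\mathbb E\|\Xi\|_p\le4p^*z$.*

The proof is in Appendix B.

**Algorithm 2 (AUTOS).** The input is $x_0,p,R,\epsilon$. For $T=1,2,4,\dots$:

1. Set $\gamma=\epsilon T/4$. Starting afresh from $x_0$, run $T$ rounds of Algorithm 1, with $x_t$ given by (8).
2. If $\mathrm{Reg}_T+\gamma(3-z^p)\le\epsilon T$, return $\bar x$.

Let $L_d=2+\ln d$. If $p$ lies outside $[L_d/(L_d-1),L_d]$, we run the algorithm with the nearest endpoint in place of $p$ and with radius $eR$. The two norms agree within a factor $e$, so $GR$ changes only by a constant factor.

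**Theorem 4.** *Suppose Assumption 1 holds with $p\in[1,\infty]$, and let $\kappa_p=\min\{p^*,2+\ln d\}$, where $1^*=\infty^*=\infty$. After*
$$O\Big(1+\frac{\kappa_p\,h^3\,GR}{\epsilon}\Big)$$
*passes, AUTOS returns $\bar x$ such that $F(\bar x)\le F(x_*)+\epsilon$ for every $x_*$ with $\|x_*-x_0\|_p\le R$.*

*Proof.* By the preceding paragraph we may assume $p^*=\kappa_p$. Convexity of $g$, the inequalities $\ell_t\le f$, and Lemma 3 give
$$T\big(F(\bar x)-F(x_*)\big)\le\mathrm{Reg}_T+\gamma(3-z^p).$$
So the output is correct whenever the test succeeds.

By Theorem 2, (3) and Lemma 3, we have $\mathrm{Reg}_T\le Bz$ with $B=592p^*h^3GR$. Once $T\ge4B/\epsilon$, we have $\gamma\ge B$. The tested quantity is then at most $\gamma(3+z-z^p)\le4\gamma=\epsilon T$, and the test succeeds. The lengths of the runs form a geometric series, which proves the bound. ∎

### 4.4 Local error bounds and applications

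Let $\Omega_*\neq\emptyset$ be the optimal set and $F_*$ the optimal value. We use the condition of Xu et al. (2016), now in any $\ell_p$ norm.

**Definition 2 (Local error bound).** There are $c>0$ and $\theta\in(0,1]$ such that $\operatorname{dist}_p(x,\Omega_*)\le c(F(x)-F_*)^\theta$ whenever $F(x)-F_*\le\epsilon$.

**Theorem 5.** *Suppose Assumption 1 and the local error bound hold, and $F(x_0)-F_*\le\epsilon_0$ with $\epsilon_0>\epsilon$. Let $\epsilon_s=2^{-s}\epsilon_0$. In stage $s=1,\dots,\lceil\log_2(\epsilon_0/\epsilon)\rceil$, run AUTOS from the previous output with radius $c\epsilon_{s-1}/\epsilon^{1-\theta}$ and accuracy $\epsilon_s$. The final output is $\epsilon$-optimal, and the number of passes is*
$$O\Big(\Big(1+\frac{\kappa_ph^3cG}{\epsilon^{1-\theta}}\Big)\Big\lceil\log_2\frac{\epsilon_0}\epsilon\Big\rceil\Big).$$

*Proof.* Suppose stage $s$ starts at $x$ with $F(x)-F_*\le\epsilon_{s-1}$. Let $x_*$ be a nearest optimal point, $\lambda=\epsilon/\epsilon_{s-1}<1$, and $x'=x_*+\lambda(x-x_*)$. Convexity gives $F(x')-F_*\le\epsilon$. Also, $x_*$ is a nearest optimal point to $x'$. Hence $\lambda\|x-x_*\|_p\le c\epsilon^\theta$, so the radius is valid. Now apply Theorem 4 and induct on $s$. ∎

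**Formulas of sums and maxima.** Every tree of sum nodes and maxima of size $S$, however unbalanced, can be rewritten as a convex circuit of size $O(S)$ and depth $O(\log S)$ (Appendix C). All such functions can therefore be minimized in $\widetilde O(GR/\epsilon)$ passes in every $\ell_p$ norm. If $g$ is polyhedral, Hoffman's bound gives $\theta=1$, and the convergence is linear.

**Norm regression.** For $f(x)=\|Ax-b\|_q$ with $m$ rows, $h=O(\log m)$ and $G=\|A\|_{p\to q}$. The bound is $\widetilde O(\|A\|_{p\to q}R/\epsilon)$ for all $p,q\in[1,\infty]$, and it extends to nested mixed norms with boundedly many levels. The case $p=q=\infty$ recovers Sherman's rate up to logarithms.

**Input-convex networks.** A network with $h$ layers of monotone convex Lipschitz activations (Amos et al., 2017) is a circuit of depth $h$. The bound for minimizing it over its input involves its true Lipschitz constant. The product of its layer norms can be exponentially larger.

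## 5 Linear Dependence on the Depth

A simpler pass suffices for norms of *type 2*. These are the norms for which $\mathbb E\|\sum_t\eta_t\xi_t\|\le\tau(\sum_t\|\xi_t\|^2)^{1/2}$ for all finite sequences. For $\ell_2$ we have $\tau=1$. For $\ell_p$ with $p\ge2$, Khintchine's inequality gives $\tau=O(\sqrt{\kappa_p})$.

In this section gates may have any number of inputs, and the weights on inputs that are leaves may have either sign. Inequalities (3) still hold. Each gate has a continuous prox function $\omega_v:U_v\to[0,D_v^2]$, where $D_v\ge1$, that is 1-strongly convex for the norm with unit ball $U_v-U_v$. A pass may now solve $O(1)$ prox problems at each gate. Let $\Lambda$ be the largest sum of the $D_v$ along a path.

For two inputs, John's ellipsoid gives $D_v=1$, so $\Lambda\le h$ in the setting of Definition 1. For a maximum of $m$ terms, or the largest eigenvalue of an $m\times m$ affine symmetric matrix, entropy gives $D_v^2\le1+\ln m$.

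**Algorithm 3.** Work on the original circuit, with scores $Y_{v,t}=\sum_{s\le t}w_s\ell_{v,s}(x_s)$. At each gate put
$$o_{v,t}=\max_{u,u'\in U_v}\sum_i(u_i-u_i')e_{i,t},\qquad\sigma_{v,t}=\Big(\sum_{s\le t}o_{v,s}^2\Big)^{1/2}.$$
Choose $u_{v,t}$ as in step 1 of Algorithm 1, with the entropy term replaced by $\sigma_{v,t-1}\omega_v(u)/D_v$. Output $\ell_t=\ell_{\mathrm{root},t}$.

**Theorem 6.** *Suppose $N(\xi)\le M\|\xi\|$ for a norm with type-2 constant $\tau$. Then Algorithm 3 satisfies*
$$\mathrm{Reg}_T\le7\tau\Lambda M\log_2(2T)\,P,\qquad P=\Big(\sum_{t\le T}\|\Delta_t\|^2\Big)^{1/2}.$$
*For $p=2$, AUTOS with this pass needs $O((1+n)\log(2+n))$ passes, where $n=\Lambda GR/\epsilon$.*

*Proof.* Fix a gate, and define $\Psi_t$ as before with the new regularizer. The dual norm of $(e_{i,t})_i$ is $o_{v,t}$, so strong convexity gives
$$\Psi_t\le\Psi_{t-1}+w_t\ell_{v,t}(x_t)+\min\{o_{v,t},\ D_vo_{v,t}^2/(2\sigma_{v,t-1})\}.$$
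Distinguishing whether $o_{v,t}\le\sigma_{v,t-1}$, we bound the minimum by $\sqrt2D_vo_{v,t}^2/\sigma_{v,t}$. These terms sum to at most $2\sqrt2D_v\sigma_{v,T}$, and the final regularizer is at most $D_v\sigma_{v,T}$. So (7) holds with $4D_v\sigma_{v,T}$ in place of $12\mu_{v,T}$.

Take a policy attaining all maxima in (2) at $\bar x$. Let $q_v$ be the sum, over paths from $v$ to the root, of the product of the policy's weights. It is non-negative at every gate. Since $Y_{v,T}=W_Tf_v(\bar x)$ at leaves, unrolling (7) gives the first inequality below, and induction using (3) gives the second:
$$\mathrm{Reg}_T\le4\sum_{\text{gates }v}q_vD_v\sigma_{v,T},\qquad\sum_{\text{gates }v}q_vD_vN_v(\xi)\le\Lambda N(\xi).\tag{9}$$

Let $n_{v,k}$ be the $k$-th largest of $N_v(\Delta_1),\dots,N_v(\Delta_T)$. Because $o_{v,t}\le N_v(\Delta_t)$, grouping the terms dyadically gives
$$\sigma_{v,T}\le\sum_{k=1,2,4,\dots\le T}\sqrt k\,n_{v,k}.$$

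Fix $k$. Keep each $t$ independently with probability $1/k$, and let $\xi$ be the sum of $\eta_t\Delta_t$ over the kept indices. Then $\mathbb E\|\xi\|\le\tau P/\sqrt k$. By Jensen's inequality, the average of $N_v(\xi)$ over the signs is at least $N_v(\Delta_t)$ for every kept $t$. One of the $k$ largest terms is kept with probability at least $1-1/e$. Hence $\mathbb EN_v(\xi)\ge(1-1/e)n_{v,k}$.

Taking expectations in the second inequality of (9) gives
$$\sum_vq_vD_v\sqrt k\,n_{v,k}\le\tfrac e{e-1}\tau\Lambda MP.$$
Summing over $k$ proves the first claim.

For $p=2$, after rescaling, $M=2GR$ and $P=4\sqrt2\,z$. The proof of Theorem 4 then applies with $B=80\Lambda GR\log_2(2T)$. ∎

## 6 An Accelerated Frank–Wolfe Method

Let $\mathcal Y$ be a compact convex set whose support function is computed by a circuit with $b_v=0$ and $\phi_v=0$. This covers every polytope over which linear optimization is a max-plus dynamic program. Let $Q$ be convex on $\mathbb R^d$ and $L$-smooth in the $\ell_q$ norm, where $1\le q\le2$. Let $p$ be the conjugate exponent and $\mathcal D$ the $\ell_q$ diameter of $\mathcal Y$.

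With only linear optimization over $\mathcal Y$, the rate $L\mathcal D^2/T$ is optimal in high dimension (Jaggi, 2013). Dubois-Taine et al. (2022) accelerate it by making many oracle calls per iteration. We use one pass per iteration, within the Fenchel game of Wang et al. (2021).

Take $y_0\in\mathcal Y$, $x_0=-\nabla Q(y_0)$ and $w_t=t$. In round $t$, let $a_t\in\mathcal Y$ be the slope output by Algorithm 3, and set
$$y_t=\Big(1-\frac2{t+1}\Big)y_{t-1}+\frac2{t+1}a_t,\qquad x_t=-\nabla Q(y_t).$$
Neither $L$ nor $\mathcal D$ is needed as input.

**Theorem 7.** *The iterates lie in $\mathcal Y$ and satisfy*
$$Q(y_T)-\min_{\mathcal Y}Q=O\Big(\frac{\kappa_p\Lambda^2\log^2(2T)\,L\mathcal D^2}{T^2}\Big).$$

*Proof.* Let $y_*$ be a minimizer. Smoothness and convexity give
$$Q(y_{t-1})\ge Q(y_t)-\langle x_t,y_{t-1}-y_t\rangle+\tfrac1{2L}\|x_t-x_{t-1}\|_p^2,$$
$$Q(y_*)\ge Q(y_t)-\langle x_t,y_*-y_t\rangle.$$
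Add these with weights $W_{t-1}$ and $w_t$, and use $W_ty_t=W_{t-1}y_{t-1}+w_ta_t$. This gives
$$W_tQ(y_t)-W_{t-1}Q(y_{t-1})-w_tQ(y_*)\le w_t\langle x_t,y_*-a_t\rangle-\tfrac{W_{t-1}}{2L}\|x_t-x_{t-1}\|_p^2.$$

We have $\langle\bar x,y_*\rangle\le f(\bar x)$, where $f$ is the support function, and $W_{t-1}\ge t^2/4$ for $t\ge2$. Summing over $t$, with $P_1^2=\sum_{t\ge2}\|\Delta_t\|_p^2$, yields
$$W_T(Q(y_T)-Q(y_*))\le\mathrm{Reg}_T-P_1^2/(8L).$$

Theorem 6 applies with $M=\mathcal D$, and $\|\Delta_1\|_p\le L\mathcal D$. So $\mathrm{Reg}_T\le B(L\mathcal D+P_1)$ with $B=7\tau\Lambda\mathcal D\log_2(2T)$. The right-hand side above is therefore at most $BL\mathcal D+2LB^2$. Dividing by $W_T\ge T^2/2$ finishes the proof. ∎

## 7 Conclusions

For convex circuits of polylogarithmic depth, access to the circuit gives complexity $\widetilde O(GR/\epsilon)$ in every $\ell_p$ norm, and $\widetilde O(cG/\epsilon^{1-\theta})$ under a local error bound. No max-representation, operator norm or smoothing schedule has to be designed. We do not know whether the dependence on depth can be removed for general circuits. Our bounds use the global Lipschitz constant and exact solutions of the small subproblems, and we have not tested the method numerically.

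## Appendix A. Proof of Lemma 1

Fix any policy $u^0$, with minorants $\ell^0_v$. Let $\ell^0$ be the one at the root, and put $\tilde f_v=f_v-\ell_v^0$. At leaves $\tilde f_v=0$, and at sum nodes $\tilde f_v=\sum_iu_i\tilde f_i$.

Consider a gate $v$, and let $n=\dim U_v\le2$. Choose $u^1,\dots,u^n\in U_v$ to maximize the volume spanned by the vectors $u^j-u^0_v$. By Cramer's rule, every $u\in U_v$ can be written as
$$u-u_v^0=\sum_js_j(u)(u^j-u_v^0),$$
where each $s_j$ is affine and $|s_j(u)|\le1$. Define the affine functions $\beta_j=\sum_i(u^j_i-u^0_{v,i})\ell_i^0$. Then
$$\tilde f_v=\max_{u\in U_v}\ \sum_iu_i\tilde f_i+\sum_j\Big(\frac{1+s_j(u)}2\beta_j+\frac{1-s_j(u)}2(-\beta_j)\Big)-\phi_v(u)+\phi_v(u_v^0).$$

This is a gate with at most six inputs, namely the $\tilde f_i$ and the new leaves $\pm\beta_j$. Its weights are non-negative and range over an injective affine image of $U_v$. The same identity holds for each fixed $u$ with minorants in place of functions, which gives the correspondence of policies. One sweep through the original circuit evaluates all the $\beta_j$, and one reverse sweep applies the adjoint map.

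The slope of $\beta_j$ is a difference of two points of $K_v$, so $|\langle\nabla\beta_j,\xi\rangle|\le N_v(\xi)$. We show by induction that $H_v\le2h_vN_v(\xi)$ at the vector in the statement. This is clear at the zero leaves, and follows from (3) at sum nodes. At a gate,
$$H_v\le\max_{u\in U_v}\sum_iu_i\cdot2(h_v-1)N_i(\xi)+2N_v(\xi)\le2h_vN_v(\xi).\qquad∎$$

## Appendix B. Proof of Lemma 3

Let $L_t=\sum_{s\le t}(\ell_s+g)$, and let $M_t$ be the minimum value in (8), with $M_0=0$. Denote by $E$ the sum to be bounded, and drop the index $j$ when treating a single coordinate. We use one standard fact: if $\bar y$ minimizes the sum of a convex function and a differentiable convex function $\rho$, then the objective at $y$ exceeds the minimum by at least the Bregman divergence of $\rho$ from $\bar y$ to $y$.

**The case $p\ge2$.** Put $r_{-1}=r_0=0$, so that $x_0=0$ minimizes $\rho_0$. Clarkson's inequality and convexity show that the Bregman divergence of $|\cdot|^p$ between points at distance $|\Delta|$ is at least $2|\Delta/2|^p$. Since $\rho_t\ge\rho_{t-1}$,
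$$M_t\ge M_{t-1}+(\ell_t+g)(x_t)+\gamma\sum_j\Big(2|\Delta_{t,j}/2|^p+\tfrac12r_{t-2,j}^{p-2}\Delta_{t,j}^2\Big).$$

Fix a coordinate with $r=r_T>0$, and let $V=V_T=16pr^2$. We claim that its bracketed terms sum over $t$ to at least $2r^p$. This is clear if some $|\Delta_t|\ge2r$.

Otherwise every $\Delta_t^2<V/(4p)$. Let $t_0$ be the first index with $V_{t_0}\ge(1-1/p)V$. Then $\sum_{t\ge t_0+2}\Delta_t^2\ge V/(2p)=8r^2$. For these $t$, Bernoulli's inequality gives
$$r_{t-2}^{p-2}\ge(1-1/p)^{p/2}r^{p-2}\ge r^{p-2}/2.$$
The claim follows.

Finally, $M_T\le L_T(x_*)+\gamma\rho_T(x_*)$. Using $r^{p-2}y^2\le r^p+|y|^p$ and $\sum_jr_{T,j}^p=z^p$, we get $\rho_T(x_*)\le\frac32+\frac12z^p$. Hence $E\le\frac32\gamma(1-z^p)\le\gamma(3-z^p)$. Khintchine's inequality gives $\mathbb E\|\Xi\|_p\le\sqrt p\,Z=4pz$.

**The case $1<p<2$.** The function $\chi(\cdot,m)$ is convex. The regularizers $\rho_t$ and $\rho_{t+1}$ differ only in coordinates where $|x_t|=m_t>m_{t-1}$. In such a coordinate, both have the same value and derivative at $x_t$. So $x_t$ also minimizes $L_t+\gamma\rho_{t+1}$, with the same value $M_t$. For $t=0$ this holds directly.

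Write $m=m_T$. On $[-m,m]$, the function $|\cdot|^p$ is $(p-1)m^{p-2}$-strongly convex. Omitting coordinates with $m=0$, we obtain
$$M_{t+1}\ge M_t+(\ell_{t+1}+g)(x_{t+1})+\gamma\frac{p-1}2\sum_jm_j^{p-2}\Delta_{t+1,j}^2.$$

Young's inequality gives $pm^{p-1}|y|\le\frac{p-1}2m^p+2^{p-1}|y|^p$. It follows that $\chi(y,m)\le2|y|^p-\frac{p-1}2m^p$ for $|y|\le m$, and this bound is immediate for $|y|\ge m$. From $M_T\le L_T(x_*)+\gamma\rho_{T+1}(x_*)$ we get
$$E\le3\gamma-\gamma\frac{p-1}2\sum_j\big(m_j^p+m_j^{p-2}V_{T,j}\big).$$

We have $V^{p/2}\le m^p+m^{p-2}V$, as one sees by distinguishing whether $V\le m^2$. Hence $E\le\gamma(3-z^p)$. Jensen's inequality gives $\mathbb E\|\Xi\|_p\le Z\le2z/(p-1)\le4p^*z$. ∎

## Appendix C. Balancing Formulas

We use the method of Brent (1974). Make the tree binary, with operations $+$ and $\max$. Label each edge by a map $y\mapsto\max\{\alpha y+\beta,\beta'\}$, where $\alpha>0$ is a constant, $\beta$ and $\beta'$ are nodes of the new circuit, and $\beta'$ may be absent. Initially the labels carry the weights of the sum nodes. Two such maps compose as
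$$\max\{\alpha_2\max\{\alpha_1y+\beta_1,\beta_1'\}+\beta_2,\ \beta_2'\}=\max\big\{\alpha_2\alpha_1y+\alpha_2\beta_1+\beta_2,\ \max\{\alpha_2\beta_1'+\beta_2,\beta_2'\}\big\}.$$
The family is also closed under adding a computed node and under taking the maximum with one. So a leaf and its parent can be removed, and the sibling's edge relabeled, with $O(1)$ new sum nodes and maxima.

Every binary tree of size $S$ can be reduced to constant size by $O(S)$ such operations, arranged in $O(\log S)$ rounds of non-interfering operations (Abrahamson et al., 1989). The resulting convex circuit computes the same function and has size $O(S)$ and depth $O(\log S)$. ∎
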